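\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}
\title{Dimension of the span of words in generic matrices\\ in the infinite rank limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We consider the linear span of the words of length $n$ in $d\geq 2$
  generic $N\times N$ matrices, the span of their traces, and the space
  of all invariants of degree $n$. The first two are dual to the spans
  of homogeneous and uniform matrix product states. We prove that, as
  $n,N\to\infty$ with $n/N^{2}$ fixed, the three spaces have the same
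  growth exponent, weight by weight, and we express it by a variational
  formula. Almost all words are linearly independent for $n/N^{2}<1/4$.
  For $n/N^{2}>1/4$ only an exponentially small fraction of them are.
  The transition is of the third order, and its position and leading
  coefficient do not depend on the weight. This proves a conjecture of
  Berenstein and Yan. For the invariants we obtain the Tracy--Widom law
  in the critical window.
\end{abstract}

\section*{Introduction}

The study of linear relations between products of matrices starts with
the theorem of Amitsur and Levitzki \cite{AL}, by which $N\times N$
matrices satisfy a polynomial identity of degree $2N$. Procesi
\cite{Procesi} and Razmyslov \cite{Razmyslov} derived all such
relations from the Cayley--Hamilton theorem. Their description does not
say how many products remain independent. This number is the Hilbert
function of the algebra of generic matrices. It has been computed for
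$N=2$ and, as far as we know, for no larger $N$ (see
\cite{DF,Seynnaeve}).

The same question arises for matrix product states. Navascu\'es and
V\'ertesi \cite{NV} observed that polynomial identities are the linear
equations of homogeneous states of bond dimension $N$. For uniform
states on a ring, products are replaced by their traces. De Lazzari,
Motwani and Seynnaeve \cite[Problem 1.1]{DMS} asked for the dimension
of the span of these states and of its weight spaces. They studied
$N=d=2$ in detail, and showed for $d\geq3$ that the span is a proper
subspace of the cyclic tensors once $n\geq(N+1)(N+2)/2$. Thus the
dimension is exponential in $n$ when $n\leq N$, and it is polynomially
bounded when $N$ is fixed \cite{NV}. Its behavior between these two
regimes has not been determined.

If products of traces are allowed, one obtains the ring of invariants,
whose Hilbert series is a unitary matrix integral. The saddle points of
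this integral were studied by Sundborg \cite{Sundborg} and by Aharony,
Marsano, Minwalla, Papadodimas and Van Raamsdonk \cite{AMMPV}. In
\cite{HIW} the end of the exponential growth was related to the
Gross--Witten--Wadia transition. For two matrices Berenstein and Yan
\cite{BY}, using the results of \cite{PPY} and numerical data,
conjectured that it occurs at $n=N^{2}/4$ whatever the proportions of
the letters. The value $N^{2}/4$ has also been advocated by O'Connor.
These arguments are heuristic. They do not apply to words or to single
traces, for which no integral formula is known.

Here we find the asymptotics of all three dimensions as $N\to\infty$.
Fix $d\geq2$ and let $X_{1},\dots,X_{d}$ be $N\times N$ matrices whose
entries are independent variables over $\mathbb{C}$. A word has
\emph{weight} $\bn=(n_{1},\dots,n_{d})$ if it contains $X_{i}$ exactly
$n_{i}$ times. We put $n=\sum n_{i}$ and denote by
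\begin{itemize}
\item $r_{N}(\bn)$ the dimension of the span of the words of weight $\bn$,
\item $w_{N}(\bn)$ the dimension of the span of their traces,
\item $h_{N}(\bn)$ the dimension of the span of the products of traces
  of total weight $\bn$.
\end{itemize}
The numbers $w_{N}(\bn)$ are the weight multiplicities asked for in
\cite{DMS}. For a probability measure $\mu$ on the unit circle we write
$\hat\mu(k)=\int z^{k}\,d\mu$ and $b_{k}(\mu)=|\hat\mu(k)|^{2}$, and for
$a>0$ we set
\begin{equation}\label{eq:functionals}
  I(\mu)=\sum_{k\geq1}\frac{b_{k}(\mu)}{k},\qquad
  \Phi(a,\mu)=\inf_{0<x<1}\Big[\sum_{k\geq1}\frac{b_{k}(\mu)}{k}x^{k}-a\ln x\Big].
\end{equation}

\begin{theorem}\label{thm:limit}
  Let $N\to\infty$ and $\bn/N^{2}\to\ba\in(0,\infty)^{d}$. Then
  \[
    N^{-2}\ln r_{N}(\bn),\qquad N^{-2}\ln w_{N}(\bn),\qquad N^{-2}\ln h_{N}(\bn)
  \]
  converge to the same limit
  \begin{equation}\label{eq:S}
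    S(\ba)=\sup_{\mu}\Big[\sum_{i=1}^{d}\Phi(a_{i},\mu)-I(\mu)\Big].
  \end{equation}
\end{theorem}

Put $c=\sum a_{i}=\lim n/N^{2}$. The number of all words of weight $\bn$
has the growth exponent $S_{0}(\ba)=\sum a_{i}\ln(c/a_{i})$.

\begin{theorem}[Phase transition]\label{thm:transition}
  If $c\leq\frac14$, then $S(\ba)=S_{0}(\ba)$. If $c>\frac14$, then
  \begin{equation}\label{eq:deficit}
    0<S_{0}(\ba)-S(\ba)\leq\int_{1/4}^{c}\ln\frac{(4s+1)^{2}}{16s}\,ds.
  \end{equation}
  As $c\downarrow\frac14$ with $\ba/c$ fixed,
  \begin{equation}\label{eq:cubic}
    S_{0}(\ba)-S(\ba)=\Big(\frac43+o(1)\Big)\Big(c-\frac14\Big)^{3}.
  \end{equation}
\end{theorem}

This proves the conjecture of \cite{BY}. The numerical fit in \cite{BY}
corresponds to the power $2.77$ in \eqref{eq:cubic}, and the true power
is $3$.

We also describe the transition on a finer scale. Let $r_{\infty}(\bn)$,
$w_{\infty}(\bn)$ and $h_{\infty}(\bn)$ be the numbers of words, of
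necklaces (words up to rotation) and of multisets of nonempty necklaces
of weight $\bn$. Let $F_{2}$ be the GUE Tracy--Widom distribution
function.

\begin{theorem}[Critical window]\label{thm:window}
  Fix $\theta<1$ and let $n\to\infty$ with $\max_{i}n_{i}\leq\theta n$.
  Put $t=(N-2\sqrt n)/n^{1/6}$.
  \begin{enumerate}[(I)]
  \item Uniformly in $N$ we have $h_{N}(\bn)/h_{\infty}(\bn)=F_{2}(t)+o(1)$.
  \item For every $A>0$ the three ratios
    $r_{N}(\bn)/r_{\infty}(\bn)$, $w_{N}(\bn)/w_{\infty}(\bn)$ and
    $h_{N}(\bn)/h_{\infty}(\bn)$ are $1-O(n^{-A})$ if $t\geq\ln^{4}n$,
    and $O(n^{-A})$ if $t\leq-\ln^{4}n$.
  \end{enumerate}
\end{theorem}

In terms of the degree, the whole transition therefore takes place at
$n=N^{2}/4+O(N^{4/3}\ln^{4}N)$.

Section \ref{sec:notation} expresses $h_{N}$ through a unitary integral
and through a measure on Young diagrams, and lists the known results
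that we use. In Section \ref{sec:variational} we obtain \eqref{eq:S}
for the invariants and prove Theorem \ref{thm:transition}. In Section
\ref{sec:words} we pass from the invariants to words and single traces,
which completes the proof of Theorem \ref{thm:limit}. Section
\ref{sec:window} contains the proof of Theorem \ref{thm:window}. The
questions that we leave unanswered are collected in the Conclusion.

\section{Notation and a measure on Young diagrams}
\label{sec:notation}

We recall three facts from \cite{Procesi,Razmyslov}. Products of traces
span the ring of invariants of $GL_{N}$ acting on $\Mat_{N}^{d}$ by
conjugation. There are no relations of degree at most $N$, so
$h_{N}(\bn)=h_{\infty}(\bn)$ for $N\geq n$. Finally, any $N\times N$
matrices $u_{1},\dots,u_{N+1}$ satisfy
\begin{equation}\label{eq:fundamental}
  \sum_{\sigma\in S_{N+1}}\operatorname{sgn}(\sigma)
  \prod_{\text{cycles }(i_{1}\dots i_{l})\text{ of }\sigma}
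  \tr(u_{i_{1}}\cdots u_{i_{l}})=0.
\end{equation}
Multiplication by $X_{i}$ or by $\tr X_{i}$ is injective, so $r_{N}$ and
$h_{N}$ are nondecreasing in each $n_{i}$.

Let $U$ be a Haar distributed element of $U(N)$ and $\mu_{U}$ the
empirical measure of its eigenvalues. The character of the polynomial
functions of one matrix is
\begin{equation}\label{eq:G}
  G_{U}(x)=\exp\Big(\sum_{k\geq1}\frac{|\tr U^{k}|^{2}}{k}x^{k}\Big)
  =\sum_{m\geq0}g_{m}(U)x^{m}.
\end{equation}
Note that $|\tr U^{k}|^{2}=N^{2}b_{k}(\mu_{U})$ and $g_{m}(U)\geq0$. The
Molien--Weyl formula reads
\begin{equation}\label{eq:molien}
  h_{N}(\bn)=\E\prod_{i=1}^{d}g_{n_{i}}(U).
\end{equation}

For symmetric functions we follow \cite{Macdonald}. Thus
$p_{\rho}=\sum_{\lambda}\chi^{\lambda}(\rho)s_{\lambda}$ are the power
sums, the Schur functions $s_{\lambda}$ are orthonormal,
$\langle p_{\rho},p_{\rho'}\rangle=z_{\rho}\delta_{\rho\rho'}$, and
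$\ell(\lambda)$ is the number of rows of $\lambda$. For each
$\rho\vdash n$ the formula
\[
  M_{\rho}(\lambda)=\chi^{\lambda}(\rho)^{2}/z_{\rho}
\]
defines a probability measure on the diagrams with $n$ boxes, and
$M_{1^{n}}$ is the Plancherel measure. We have
$\prod_{i}G_{U}(x_{i})=\sum_{\rho}z_{\rho}^{-1}p_{\rho}(x)|p_{\rho}(U)|^{2}$.
By the orthogonality of the characters of $U(N)$,
$\E|p_{\rho}(U)|^{2}=z_{\rho}M_{\rho}(\ell\leq N)$. Let
$\gamma_{\rho}\geq0$ be the coefficient of $x^{\bn}$ in
$p_{\rho}(x_{1},\dots,x_{d})$. Then
$h_{N}(\bn)=\sum_{\rho}\gamma_{\rho}M_{\rho}(\ell\leq N)$, and in
particular $h_{\infty}(\bn)=\sum_{\rho}\gamma_{\rho}$. Hence
\begin{equation}\label{eq:measure}
  \frac{h_{N}(\bn)}{h_{\infty}(\bn)}=\Prob_{\bn}(\ell\leq N),\qquad
  \Prob_{\bn}=\frac{1}{h_{\infty}(\bn)}\sum_{\rho\vdash n}\gamma_{\rho}M_{\rho}.
\end{equation}

We use the following known results.

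\begin{prop}[\cite{HP}]\label{prop:ldp}
  In the weak topology, $\mu_{U}$ satisfies the large deviation
  principle with speed $N^{2}$ and good rate function
  $I(\mu)=\iint\ln|z-z'|^{-1}d\mu(z)\,d\mu(z')$.
\end{prop}

This is the same $I$ as in \eqref{eq:functionals}, by the Fourier
expansion of the logarithm.

\begin{prop}[\cite{GW,Wadia}, proved in \cite{Johansson}]\label{prop:gww}
  For $\beta>1$,
  \[
    \lim_{N\to\infty}N^{-2}\ln\E\,e^{\beta N\operatorname{Re}\tr U}
    =\beta-\tfrac12\ln\beta-\tfrac34.
  \]
\end{prop}

\begin{prop}[\cite{BDJ}, Theorem 1.1 and the estimates after it]\label{prop:bdj}
  Under $M_{1^{n}}$ the variable $\xi_{n}=(\ell(\lambda)-2\sqrt n)/n^{1/6}$
  converges in distribution to $F_{2}$. There are $C_{0},c_{0}>0$ such
  that $M_{1^{n}}(|\xi_{n}|\geq s)\leq C_{0}\exp(-c_{0}s^{3/5})$ for all
  $s\geq0$ and all large $n$.
\end{prop}

In \cite{BDJ} this is stated for the longest increasing subsequence of
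a random permutation, which has the same law as $\ell(\lambda)$.

\section{Variational problem for the growth exponent}
\label{sec:variational}

We first read off the exponent of $h_{N}$ from \eqref{eq:molien}. Then
we bound the supremum \eqref{eq:S} from below by trial measures and
from above by a test function.

\subsection{Number of invariants as an exponent of a functional}

\begin{lemma}\label{lem:invariants}
  If $\bn/N^{2}\to\ba\in(0,\infty)^{d}$, then
  $N^{-2}\ln h_{N}(\bn)\to S(\ba)$.
\end{lemma}
\begin{proof}
  \emph{Upper bound.} The coefficients in \eqref{eq:G} are nonnegative,
  so $g_{m}(U)\leq x^{-m}G_{U}(x)$ for $0<x<1$. This means that
  \[
    g_{m}(U)\leq\exp\big(N^{2}\Phi(m/N^{2},\mu_{U})\big).
  \]
  Taking $x=\frac12$ we get $0\leq\Phi(a,\mu)\leq(1+a)\ln2$. For
  $a\leq a'$ we have
  $\Phi(a,\mu)\leq\Phi(a',\mu)\leq\frac{a'}{a}\Phi(a,\mu)$. Hence
  $\Phi(n_{i}/N^{2},\mu)\to\Phi(a_{i},\mu)$ uniformly in $\mu$. As an
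  infimum of continuous functions, $\Phi(a_{i},\cdot)$ is upper
  semicontinuous. Formula \eqref{eq:molien}, Proposition \ref{prop:ldp}
  and the upper bound in Varadhan's lemma \cite[Lemma 4.3.6]{DZ} give
  $\limsup N^{-2}\ln h_{N}(\bn)\leq S(\ba)$.

  \emph{Lower bound.} Fix $\mu$ with $I(\mu)<\infty$ and write
  $b_{k}=b_{k}(\mu)$. Put
  \[
    x_{i}^{*}=\sup\Big\{x\in(0,1):\sum_{k}b_{k}x^{k}\leq a_{i}\Big\}.
  \]
  Choose $x_{i}\in(0,x_{i}^{*})$, an integer $K$ and
  $\varepsilon\in(0,1)$. Below $k$ runs over the integers in $[1,K]$
  with $b_{k}>0$. Let
  \[
    m_{ik}=\lfloor N^{2}b_{k}x_{i}^{k}/k\rfloor,\qquad n_{i}'=\sum_{k}km_{ik}.
  \]
  Since $\sum_{k}b_{k}x_{i}^{k}<a_{i}$, for large $N$ we have
  $n_{i}'\leq n_{i}$, and so $h_{N}(\bn)\geq h_{N}(\bn')$. The conditions
  $b_{k}(\mu')>(1-\varepsilon)b_{k}$ define an open neighborhood
  $\mathcal{O}$ of $\mu$. If $\mu_{U}\in\mathcal{O}$, we keep one term in
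  the expansion of \eqref{eq:G} and obtain
  \[
    g_{n_{i}'}(U)\geq\prod_{k}\frac{1}{m_{ik}!}
    \Big(\frac{(1-\varepsilon)N^{2}b_{k}}{k}\Big)^{m_{ik}}.
  \]
  Stirling's formula and Proposition \ref{prop:ldp} now give
  \[
    \liminf N^{-2}\ln h_{N}(\bn)\geq
    \sum_{i}\sum_{k}\frac{b_{k}x_{i}^{k}}{k}\ln\frac{e(1-\varepsilon)}{x_{i}^{k}}-I(\mu).
  \]
  As $\varepsilon\to0$ and $K\to\infty$, the $i$-th summand tends to
  \begin{equation}\label{eq:summand}
    \sum_{k\geq1}\frac{b_{k}x_{i}^{k}}{k}-\ln x_{i}\sum_{k\geq1}b_{k}x_{i}^{k}.
  \end{equation}
  Let $x_{i}\uparrow x_{i}^{*}$. If $x_{i}^{*}<1$, the second sum tends to
  $a_{i}$, so the limit of \eqref{eq:summand} is at least
  $\Phi(a_{i},\mu)$. If $x_{i}^{*}=1$, the limit is $\sum_{k}b_{k}/k$.
  This is again at least $\Phi(a_{i},\mu)$, as we see by letting $x\to1$
  in \eqref{eq:functionals}. It remains to take the supremum over $\mu$.
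\end{proof}

\subsection{Maximum of the functional}

\begin{lemma}\label{lem:trial}
  If $c\leq\frac14$, then $S(\ba)\geq S_{0}(\ba)$. If $c>\frac14$, then
  the second inequality in \eqref{eq:deficit} holds.
\end{lemma}
\begin{proof}
  We drop the terms with $k\geq2$ in $\Phi$ and minimize over all $x>0$.
  This gives $\Phi(a,\mu)\geq a\ln(eb_{1}(\mu)/a)$, and therefore
  \begin{equation}\label{eq:trial}
    S(\ba)-S_{0}(\ba)\geq c\ln\frac{eb_{1}(\mu)}{c}-I(\mu).
  \end{equation}
  For $c\leq\frac14$ the function
  $\frac{1}{2\pi}(1+2\sqrt c\cos\varphi)$ is a probability density with
  $b_{1}=I=c$, and the right-hand side of \eqref{eq:trial} vanishes.

  Let $c>\frac14$. By Propositions \ref{prop:ldp}, \ref{prop:gww} and
  Varadhan's lemma, for $\beta>1$ we have
  \[
    \max_{\mu}\big[\beta\operatorname{Re}\hat\mu(1)-I(\mu)\big]
    =\beta-\tfrac12\ln\beta-\tfrac34.
  \]
  A maximizer at a given $\beta$ defines a tangent line to the
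  right-hand side. Hence it satisfies
  $\operatorname{Re}\hat\mu(1)=1-\frac{1}{2\beta}$ and
  $I(\mu)=\frac14+\frac12\ln\beta$. Take $\beta=(4c+1)/2$. Then
  \eqref{eq:trial} yields
  \[
    S_{0}(\ba)-S(\ba)\leq\frac14-c+c\ln\frac{(4c+1)^{2}}{16c}+\frac12\ln\frac{4c+1}{2}.
  \]
  The last expression vanishes at $c=\frac14$, and its derivative is
  $\ln\frac{(4c+1)^{2}}{16c}$.
\end{proof}

A positive measure with $|\hat\mu(1)|>\frac12$ must have higher
harmonics. We need a sharp bound on their energy that remains valid
when the low harmonics are discounted. For $0<q<1$ put
\[
  Q(\mu)=\sum_{k\geq2}(1-q^{k-1})\frac{b_{k}(\mu)}{k},\qquad
  \psi(\delta)=\inf\big\{Q(\mu):|\hat\mu(1)|\geq\tfrac12+\delta\big\},
\]
where $\inf\emptyset=+\infty$.

\begin{lemma}\label{lem:harmonics}
  For fixed $q$ we have $\psi(\delta)\geq(\frac43-o(1))\delta^{3}$ as
  $\delta\downarrow0$. In particular, $\psi(\delta)>0$ for all $\delta>0$.
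\end{lemma}
\begin{proof}
  After a rotation we may assume that $\hat\mu(1)=-u$ with
  $u\geq\frac12+\delta$. Let $\alpha=\sqrt{8\delta}<\pi$. Let $f\geq0$ be
  the multiple of $(\alpha^{2}-\varphi^{2})_{+}^{3/2}$ whose mean over
  $[-\pi,\pi]$ is $1$. By Poisson's integral for the Bessel function
  $J_{2}$,
  \[
    f(\varphi)=1+2\sum_{k\geq1}\omega(k\alpha)\cos k\varphi,\qquad
    \omega(y)=\frac{8J_{2}(y)}{y^{2}}=1-\frac{y^{2}}{12}+O(y^{4}).
  \]
  Here $|\omega|\leq1$ and $\omega(y)=O(y^{-5/2})$ at infinity, so the
  series converges absolutely. From $\int f\,d\mu\geq0$ and the
  Cauchy--Schwarz inequality we get
  \begin{equation}\label{eq:cs}
    u\,\omega(\alpha)-\frac12\leq\sum_{k\geq2}\omega(k\alpha)\operatorname{Re}\hat\mu(k)
    \leq Q(\mu)^{1/2}\Big(\sum_{k\geq2}\frac{k\,\omega(k\alpha)^{2}}{1-q^{k-1}}\Big)^{1/2}.
  \end{equation}
  For small $\delta$ the left-hand side is at least
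  \[
    \big(\tfrac12+\delta\big)\big(1-\tfrac23\delta+O(\delta^{2})\big)-\tfrac12
    =\tfrac23\delta+O(\delta^{2}).
  \]
  Removing the denominators $1-q^{k-1}$ changes the last sum in
  \eqref{eq:cs} by $O(1)$. What remains is a Riemann sum. By the
  Weber--Schafheitlin formula \cite[\S13.41]{Watson},
  \[
    \alpha^{2}\sum_{k\geq2}k\,\omega(k\alpha)^{2}\longrightarrow
    64\int_{0}^{\infty}\frac{J_{2}(y)^{2}}{y^{3}}\,dy=\frac{64}{24}.
  \]
  So that sum equals $(1+o(1))/(3\delta)$, and
  $Q(\mu)\geq(1-o(1))\,\frac49\delta^{2}\cdot3\delta$. The last claim
  follows because $\psi$ is nondecreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}]
  Define $q\in(0,1)$ by $q^{2}=\max_{i}a_{i}/c$, and let
  $\tau_{0}=\min(1,-\frac12\ln q)$. For $0\leq\tau\leq\tau_{0}$ put
  $x_{i}=e^{\tau}a_{i}/c<1$. Then $p_{1}(x)=e^{\tau}$, and for $k\geq2$
  \[
    p_{k}(x)\leq e^{k\tau}q^{2(k-1)}\leq(e^{2\tau}q^{2})^{k-1}\leq q^{k-1}.
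  \]
  Substituting $x_{i}$ into the definition of $\Phi(a_{i},\mu)$ we obtain
  \begin{equation}\label{eq:dual}
    \sum_{i}\Phi(a_{i},\mu)-I(\mu)-S_{0}(\ba)\leq(e^{\tau}-1)b_{1}(\mu)-c\tau-Q(\mu).
  \end{equation}
  With $\tau=0$ this gives $S\leq S_{0}$. Together with Lemma
  \ref{lem:trial} it settles the case $c\leq\frac14$.

  Let $c>\frac14$ and $0<\eta<\min(c-\frac14,2c\tau_{0})$. We choose
  $\tau$ according to $\mu$. If $b_{1}(\mu)\geq c-\eta$, we take $\tau=0$,
  and the right-hand side of \eqref{eq:dual} is at most
  $-\psi(\sqrt{c-\eta}-\frac12)$. Otherwise we take $\tau=\eta/(2c)$.
  Since $e^{\tau}-1\leq\tau+\tau^{2}$, the right-hand side is then at
  most $c\tau^{2}-\eta\tau=-\eta^{2}/(4c)$. Therefore
  \begin{equation}\label{eq:min}
    S_{0}(\ba)-S(\ba)\geq
    \min\Big\{\frac{\eta^{2}}{4c},\ \psi\Big(\sqrt{c-\eta}-\frac12\Big)\Big\}>0,
  \end{equation}
  which completes the proof of \eqref{eq:deficit}.

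  Finally let $\varepsilon=c-\frac14\to0$ with $\ba/c$, and hence $q$,
  fixed. Take $\eta=\varepsilon^{5/4}$. Then
  $\eta^{2}/\varepsilon^{3}\to\infty$ and
  $\sqrt{c-\eta}-\frac12\sim\varepsilon$. By Lemma \ref{lem:harmonics} the
  minimum in \eqref{eq:min} is at least
  $(\frac43-o(1))\varepsilon^{3}$. The integrand in \eqref{eq:deficit} is
  $\ln\big(1+\frac{(4s-1)^{2}}{16s}\big)\sim4(s-\frac14)^{2}$, which gives
  the matching upper bound.
\end{proof}

\section{Convergence for words and single traces}
\label{sec:words}

In this section we merge a product of traces into one word by inserting
short connecting words between the factors. Each insertion costs a
factor $N^{2}$ in the dimension. By \eqref{eq:fundamental} fewer than $N$
insertions are needed, so the total cost is negligible on the scale
$e^{N^{2}}$.

Let $N\geq2$, and let $\mathbb{K}$ be the field of rational functions in
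the entries of the $X_{i}$. Klep and \v{S}penko \cite{KS} found bases of
$\Mat_{N}(\mathbb{K})$ that consist of words of logarithmic length. We
can afford longer words, but they must all have the same weight.

\begin{lemma}\label{lem:basis}
  Let $L=\lceil\sqrt N\rceil$ and $\bm=(32L,8L,0,\dots,0)$. There are
  words $v_{1},\dots,v_{N^{2}}$ of weight $\bm$ that form a basis of
  $\Mat_{N}(\mathbb{K})$ over $\mathbb{K}$.
\end{lemma}
\begin{proof}
  It suffices to find one pair of complex matrices at which the words of
  weight $\bm$ span $\Mat_{N}(\mathbb{C})$. In the basis
  $e_{0},\dots,e_{N-1}$ let $De_{j}=2^{j}e_{j}$. Let $Ye_{j}=e_{j+1}$ for
  $j<N-1$ and $Ye_{N-1}=0$, and let $Z$ be the transpose of $Y$. Put
  \[
    T_{0}=1,\quad T_{1}=Y,\quad T_{-1}=Z,\quad T_{L}=Y^{L},\quad T_{-L}=Z^{L},
  \]
  so that $DT_{s}=2^{s}T_{s}D$. We specialize $X_{1}=D$ and
  $X_{2}=\sum_{s}T_{s}$. Then
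  \[
    X_{1}^{j}X_{2}X_{1}^{4-j}=\sum_{s}2^{js}\,T_{s}D^{4},\qquad j=0,\dots,4.
  \]
  This is an invertible Vandermonde system, so each $T_{s}D^{4}$ is a
  combination of words of weight $(4,1,0,\dots,0)$. We multiply $8L$ such
  elements and move $D$ to the right. Since $T_{0}=1$, the span of the
  words of weight $\bm$ contains $PD^{32L}$ for every product $P$ of at
  most $8L$ matrices $T_{s}$.

  For $i<N\leq L^{2}$, each of $Y^{i}$ and $Z^{i}$ is a product of at most
  $2L$ matrices $T_{s}$. Hence every matrix unit
  $E_{ij}=Y^{i}Z^{N-1}Y^{N-1}Z^{j}$ occurs as $P$. As $D$ is invertible,
  the lemma follows.
\end{proof}

\begin{lemma}\label{lem:compare}
  For every nonzero weight $\bn$ we have
  $w_{N}(\bn)\leq\min\{r_{N}(\bn),h_{N}(\bn)\}$ and
  \begin{equation}\label{eq:compare}
    r_{N}(\bn)\leq N^{2}\,w_{N}(\bn+\bm),\qquad
    h_{N}(\bn)\leq N^{2N}\,r_{N}(\bn+N\bm).
  \end{equation}
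\end{lemma}
\begin{proof}
  The bound on $w_{N}$ is clear. The map $u\mapsto(\tr uv_{j})_{j}$ is
  injective on $\Mat_{N}(\mathbb{K})$, which proves the first inequality
  in \eqref{eq:compare}.

  In \eqref{eq:fundamental} only the identity permutation gives $N+1$
  factors. So a product of more than $N$ traces is a combination of
  products of fewer traces with the same total weight. It is thus enough
  to bound, for $1\leq k\leq N$, the dimension of the span
  $\mathcal{C}_{k}$ of the products of $k$ traces of total weight $\bn$.

  In the $k$-th tensor power of $\Mat_{N}(\mathbb{K})$ over $\mathbb{K}$,
  let $\mathcal{E}_{k}$ be the $\mathbb{C}$-span of the tensors
  $u_{1}\otimes\dots\otimes u_{k}$, where the $u_{i}$ are words of total
  weight $\bn$. The image of $\mathcal{E}_{k}$ under $\tr^{\otimes k}$
  contains $\mathcal{C}_{k}$. Consider the $\mathbb{K}$-linear map
  \begin{equation}\label{eq:merge}
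    u_{1}\otimes\dots\otimes u_{k}\longmapsto
    \big(u_{1}v_{j_{1}}u_{2}v_{j_{2}}\cdots v_{j_{k-1}}u_{k}\big)_{j_{1},\dots,j_{k-1}}.
  \end{equation}
  If the $v_{j}$ are replaced by matrix units, the entries on the right
  are exactly the coordinates of the tensor. The two bases differ by an
  invertible matrix over $\mathbb{K}$, so \eqref{eq:merge} is injective.
  On $\mathcal{E}_{k}$ each of its $N^{2(k-1)}$ components takes values in
  the $\mathbb{C}$-span of the words of weight $\bn+(k-1)\bm$. Hence
  \[
    \dim\mathcal{C}_{k}\leq\dim\mathcal{E}_{k}\leq N^{2(k-1)}\,r_{N}(\bn+(k-1)\bm).
  \]
  We sum over $k\leq N$ and use the monotonicity of $r_{N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
  For large $N$, Lemma \ref{lem:compare} gives
  \begin{equation}\label{eq:sandwich}
    N^{-2N-2}\,h_{N}(\bn-(N+1)\bm)\leq w_{N}(\bn)\leq r_{N}(\bn)\leq N^{2}\,h_{N}(\bn+\bm).
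  \end{equation}
  The entries of $(N+1)\bm$ are $O(N^{3/2})$, so both shifted weights,
  divided by $N^{2}$, tend to $\ba$. We apply Lemma \ref{lem:invariants}
  to the two ends of \eqref{eq:sandwich}.
\end{proof}

\begin{corollary}
  Let $n/N^{2}\to c\in(0,\infty)$. The span of all words of length $n$
  and the span of their traces have dimension
  $\exp\big(N^{2}S(c/d,\dots,c/d)+o(N^{2})\big)$. The exponent
  $S(c/d,\dots,c/d)$ equals $c\ln d$ if and only if $c\leq\frac14$.
\end{corollary}
\begin{proof}
  Both spaces are polynomial $GL_{d}$-modules with at most $(n+1)^{d}$
  weights. Kostka numbers are monotone in the dominance order, so the
  largest multiplicity occurs at a weight with $|n_{i}-n_{j}|\leq1$ for
  all $i,j$. Apply Theorems \ref{thm:limit} and \ref{thm:transition} to
  this weight.
\end{proof}

The comparison \eqref{eq:sandwich} also covers the remaining regime
$n\gg N^{2}$.

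\begin{prop}
  Let $N\to\infty$ and $n/N^{2}\to\infty$, with $\min_{i}n_{i}/n$ bounded
  away from zero. Then the logarithms of $r_{N}(\bn)$, $w_{N}(\bn)$ and
  $h_{N}(\bn)$ are all asymptotic to $(d-1)N^{2}\ln(n/N^{2})$.
\end{prop}
\begin{proof}
  By \eqref{eq:sandwich} it suffices to treat $h_{N}$. We have
  $G_{U}(x)\leq(1-x)^{-N^{2}}$. The Hilbert series of the invariants of
  one matrix is $\E G_{U}(x)=\prod_{j\leq N}(1-x^{j})^{-1}\leq(1-x)^{-N}$.
  Hence $h_{N}(\bn)\leq x^{-n}(1-x)^{-(d-1)N^{2}-N}$, and the choice
  $x=n/(n+N^{2})$ gives the upper bound.

  Let $V_{\lambda}$ be the irreducible polynomial $GL_{N}$-modules. By the
  Cauchy decomposition of the functions on $\Mat_{N}$,
  \[
    \mathcal{D}(m):=\sum_{\lambda\vdash m}(\dim V_{\lambda})^{2}=\binom{m+N^{2}-1}{m},\qquad
    h_{N}(\bn)=\sum_{\kappa^{i}\vdash n_{i}}\sum_{\lambda\vdash n}(c_{\kappa}^{\lambda})^{2},
  \]
  where $c_{\kappa}^{\lambda}$ is the multiplicity of $V_{\lambda}$ in
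  $V_{\kappa^{1}}\otimes\dots\otimes V_{\kappa^{d}}$ and all diagrams have
  at most $N$ rows. The Cauchy--Schwarz inequality gives
  $\prod_{i}(\dim V_{\kappa^{i}})^{2}\leq\mathcal{D}(n)\sum_{\lambda}(c_{\kappa}^{\lambda})^{2}$.
  Summing over $\kappa$ we get
  $h_{N}(\bn)\geq\prod_{i}\mathcal{D}(n_{i})/\mathcal{D}(n)$. The lower
  bound follows, because
  $\ln\mathcal{D}(m)=(N^{2}-1)\ln(m/N^{2})+O(N^{2})$ for $m\geq N^{2}$.
\end{proof}

\section{Proof of the theorem on the critical window}
\label{sec:window}

We compare the measure $\Prob_{\bn}$ of \eqref{eq:measure} with the
Plancherel measure. For $\rho\vdash n$ denote by $\nu=\nu(\rho)$ the
partition formed by the parts of $\rho$ that are greater than $1$. The
constants in this section may depend on $d$, $\theta$ and $A$.

\begin{lemma}\label{lem:mixture}
  Let $\max_{i}n_{i}\leq\theta n$. Then
  $h_{\infty}(\bn)=O(n^{d+1})\,w_{\infty}(\bn)$. For every $A>0$ there is
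  $K$ such that
  \[
    \sum_{\rho:\ |\nu|>K\ln n}\gamma_{\rho}=O(n^{-A})\,h_{\infty}(\bn).
  \]
\end{lemma}
\begin{proof}
  Put $y=\bn/n$ and $B=\gamma_{1^{n}}=n!/\prod_{i}n_{i}!$. The multinomial
  distribution with parameters $n$ and $y$ has its mode at $\bn$, so
  $By^{\bn}\geq(n+1)^{-d}$. Since $p_{1}(y)=1$ and
  $p_{k}(y)\leq\theta^{k-1}\leq\theta^{k/2}$ for $k\geq2$, we have
  $\gamma_{\rho}y^{\bn}\leq p_{\rho}(y)\leq\theta^{|\nu|/2}$. Therefore
  \[
    \gamma_{\rho}\leq(n+1)^{d}\,\theta^{|\nu|/2}B.
  \]
  There are $e^{O(\sqrt j)}$ partitions $\rho$ with $|\nu|=j$. Both claims
  follow by summation, because $B\leq h_{\infty}(\bn)$ and
  $B\leq n\,w_{\infty}(\bn)$.
\end{proof}

The next lemma shows that a small change of the cycle type has little
effect on the number of rows.

\begin{lemma}\label{lem:rows}
  Let $\rho\vdash n$ and $m=n-|\nu|$. For every $1$-Lipschitz function
  $f$,
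  \begin{equation}\label{eq:lipschitz}
    \big|\E_{M_{\rho}}f(\ell)-\E_{M_{1^{n}}}f(\ell)\big|\leq2|\nu|.
  \end{equation}
  Moreover,
  \begin{equation}\label{eq:tails}
    M_{\rho}(\ell\leq N)\leq n^{|\nu|}M_{1^{m}}(\ell\leq N),\qquad
    M_{\rho}(\ell>N)\leq n^{|\nu|}M_{1^{m}}(\ell>N-|\nu|).
  \end{equation}
\end{lemma}
\begin{proof}
  The vectors $\phi_{\sigma}=p_{\sigma}/\sqrt{z_{\sigma}}$ form an
  orthonormal basis of the symmetric functions. Suppose that $\sigma$ is
  obtained from $\sigma'$ by adding a part $k$, and that $\sigma$ has $j$
  parts equal to $k$. Multiplication by $p_{k}$ and its adjoint satisfy
  \begin{equation}\label{eq:ladder}
    p_{k}\phi_{\sigma'}=\sqrt{kj}\,\phi_{\sigma},\qquad
    p_{k}^{*}\phi_{\sigma}=\sqrt{kj}\,\phi_{\sigma'}.
  \end{equation}
  Define the operator $F$ by $Fs_{\lambda}=f(\ell(\lambda))s_{\lambda}$.
  Then $\E_{M_{\sigma}}f(\ell)=\langle\phi_{\sigma},F\phi_{\sigma}\rangle$,
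  and \eqref{eq:ladder} gives
  \begin{equation}\label{eq:commutator}
    \E_{M_{\sigma}}f(\ell)-\E_{M_{\sigma'}}f(\ell)
    =\frac{1}{\sqrt{kj}}\,\langle\phi_{\sigma},[F,p_{k}]\phi_{\sigma'}\rangle.
  \end{equation}
  By the Murnaghan--Nakayama rule,
  \[
    [F,p_{k}]s_{\kappa}=\sum_{\lambda}\pm\big(f(\ell(\lambda))-f(\ell(\kappa))\big)s_{\lambda},
  \]
  where $\lambda/\kappa$ runs over the border strips of size $k$. Only the
  strips with $1\leq\ell(\lambda)-\ell(\kappa)\leq k$ contribute. Such a
  strip contains the box $(\ell(\lambda),1)$, so it has one box on each of
  the $k$ lowest diagonals of $\lambda$. It is therefore determined by
  $\lambda$, and also by $\kappa$ together with $\ell(\lambda)$. Thus the
  vectors $[F,p_{k}]s_{\kappa}$ are pairwise orthogonal, and each has at
  most $k$ nonzero coordinates of modulus at most $k$. So
  $\|[F,p_{k}]\|\leq k^{3/2}$, and \eqref{eq:commutator} is at most $k$ in
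  modulus. We obtain \eqref{eq:lipschitz} by removing the parts of $\nu$
  one at a time and then adding $|\nu|$ parts equal to $1$.

  By \eqref{eq:ladder}, multiplication by $p_{k}$ has norm at most
  $\sqrt n$ on the degrees up to $n-k$. Hence multiplication by $p_{\nu}$
  has norm at most $n^{|\nu|/2}$ in degree $m$. It maps $s_{\kappa}$ to a
  combination of the $s_{\lambda}$ with
  $\ell(\kappa)\leq\ell(\lambda)\leq\ell(\kappa)+|\nu|$. Now
  $\phi_{\rho}=p_{\nu}\phi_{1^{m}}/\sqrt{z_{\nu}}$ with $z_{\nu}\geq1$. The
  component of $\phi_{\rho}$ with $\ell\leq N$ comes only from the
  component of $\phi_{1^{m}}$ with $\ell\leq N$. The component with
  $\ell>N$ comes only from that with $\ell>N-|\nu|$. Taking squared norms
  we get \eqref{eq:tails}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
  By Lemma \ref{lem:mixture} we may restrict the mixture
  \eqref{eq:measure} to $|\nu|\leq K\ln n$, with an error $O(n^{-A})$. For
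  these $\rho$, \eqref{eq:lipschitz} shows that the expectations of a
  bounded Lipschitz function of $\xi_{n}$ under $M_{\rho}$ and under
  $M_{1^{n}}$ differ by $O(n^{-1/6}\ln n)$. By Proposition
  \ref{prop:bdj}, $\xi_{n}$ converges to $F_{2}$ in distribution under
  $\Prob_{\bn}$ as well. Since $F_{2}$ is continuous, the distribution
  functions converge uniformly. This proves (I).

  Now let $|t|\geq\frac12\ln^{4}n$. We use the first inequality in
  \eqref{eq:tails} if $t<0$ and the second if $t>0$. For large $n$ and
  $|\nu|\leq K\ln n$, the event on the right-hand side implies
  $|\xi_{m}|\geq\frac14\ln^{4}n$. By Proposition \ref{prop:bdj} the
  right-hand side is at most
  \[
    C_{0}\exp\big(K\ln^{2}n-c_{0}4^{-3/5}\ln^{12/5}n\big)=O(n^{-A}).
  \]
  This proves (II) for $h_{N}$, already for $|t|\geq\frac12\ln^{4}n$.

  The linear relations between single traces form a subspace of the
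  relations between products of traces. Hence
  \[
    w_{\infty}(\bn)-w_{N}(\bn)\leq h_{\infty}(\bn)-h_{N}(\bn),\qquad
    w_{N}(\bn)\leq h_{N}(\bn).
  \]
  Since $h_{\infty}(\bn)=O(n^{d+1})w_{\infty}(\bn)$ and $A$ is arbitrary,
  we obtain (II) for $w_{N}$ in the same range of $t$.

  For the words we add one more generic matrix $X_{d+1}$. The map
  $u\mapsto\tr(uX_{d+1})$ shows that $r_{N}(\bn)=w_{N}(\bn,1)$ and
  $r_{\infty}(\bn)=w_{\infty}(\bn,1)$. For large $n$ the weight $(\bn,1)$
  satisfies the hypothesis of the theorem with $d+1$ letters. If
  $|t|\geq\ln^{4}n$, its value of $t$ has the same sign and modulus at
  least $\frac12\ln^{4}(n+1)$. So (II) for $r_{N}$ follows from the case
  of $w_{N}$.
\end{proof}

\section*{Conclusion}

We have answered the dimension problem for the spans of words and of
traces asymptotically, as $N\to\infty$. Below the critical window the
dimensions are found up to a factor $1+O(n^{-A})$. Above it we have
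found only the leading term of their logarithms. Exact dimensions for a
fixed $N$, and the first degree in which a relation between single
traces appears, are not determined here.

For $c>\frac14$ we do not know a closed form for \eqref{eq:S}. It would
be interesting to prove that the maximizing measure is unique up to
rotation and is supported on one arc, and that $S$ is concave.

We expect a stronger form of Theorem \ref{thm:limit} to hold for
$c>\frac14$, namely $w_{N}(\bn)/h_{N}(\bn)\to1$. Single traces would then
span almost all invariants. Another open question is the profile of the
transition for $r_{N}$ and $w_{N}$ inside the window $|t|\leq\ln^{4}n$.
It need not be the function $F_{2}$ that we obtained for $h_{N}$.

\end{document}
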